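# The sharp isoperimetric inequality for minimal surfaces in Euclidean and hyperbolic spaces of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact minimal surface of area $A$ and boundary length $L$ satisfies $L^2\ge4\pi A$ in $\mathbb R^N$ and $L^2\ge4\pi A+A^2$ in $\mathbb H^N$. There is no restriction on $N$, on the topology, or on the number of boundary components. The inequalities hold for rectifiable varifolds of density at least one, with equality only for totally geodesic round discs. They give the sharp Michael–Simon constant for surfaces in every codimension. For submanifolds of $\mathbb R^N$ of dimension $n\ge3$, the same method gives a constant that is independent of $N$ and within a factor $\sqrt e$ of the conjectured one.

## 1. Introduction

### The problem and previous results

Carleman [5] proved in 1921 that a minimal disc satisfies $L^2\ge4\pi A$. It is a long-standing conjecture that every compact minimal surface in $\mathbb R^N$ satisfies this inequality, and that every compact minimal surface in $\mathbb H^N$ satisfies $L^2\ge4\pi A+A^2$. See [7, 16, 23] for the history. The best previous results known to me are the following.

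- **Restricted boundary.** In $\mathbb R^N$ the inequality holds for weakly connected boundary (Li–Schoen–Yau [13]) and for radially connected boundary (Choe [6]). In $\mathbb H^N$ it holds for radially connected boundary (Choe–Gulliver [8]). This covers surfaces with at most two boundary components.
- **Area minimizers.** Almgren [2] proved the sharp inequality for area-minimizing surfaces in $\mathbb R^N$.
- **Small codimension.** Brendle [4] proved the sharp Euclidean inequality for minimal submanifolds of any dimension and of codimension at most two. Han and Xu [12] extended this to codimension at most four. Varifold versions, sharp in codimension at most two, are due to Gaudet [11], Santilli [18] and Tsiamis [22].
- **Arbitrary codimension.** Simon proved $L^2\ge2\pi A$ for all minimal surfaces in $\mathbb R^N$ (see [21]). Stone [20] improved this to $L^2\ge2\sqrt2\,\pi A$. Sharp $L^p$ Sobolev inequalities on complete $n$-dimensional minimal submanifolds are known for $2\le p<n$ (Xu–Zhu [24]). This range excludes the isoperimetric case $p=1$.

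To my knowledge, the conjecture for surfaces was therefore open in $\mathbb R^N$ for $N\ge7$, and in $\mathbb H^N$ for all $N\ge3$. We prove it in all cases.

### Results

Let $M$ be the complete simply connected $N$-manifold of constant curvature $-\kappa\le0$, with $N\ge2$.

An *admissible $n$-varifold* $V$ in $M$ consists of a countably $n$-rectifiable Borel set $\Sigma$ and a real multiplicity $\theta\ge1$ on $\Sigma$. We require the measure $\|V\|=\theta\,\mathcal H^n|_\Sigma$ to be finite, nonzero and compactly supported. The mass and the total first variation of $V$ are

$$
A(V)=\|V\|(M),\qquad L(V)=\sup\Big\{\int\operatorname{div}_{T_y\Sigma}X\,d\|V\|(y):\ X\in C^1_c(TM),\ |X|_g\le1\Big\}.
$$

A compact immersed submanifold $\Sigma$ defines an admissible varifold with $A(V)=|\Sigma|$. The divergence theorem gives $L(V)\le|\partial\Sigma|+\int_\Sigma|H|$, where $H$ is the trace of the second fundamental form.

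**Theorem A.** *Every admissible $2$-varifold in $M$ satisfies*

$$
L(V)^2\ \ge\ 4\pi A(V)+\kappa A(V)^2 .
$$

*Equality holds if and only if $V$ is a geodesic disc of multiplicity one in a totally geodesic plane. In particular, every compact immersed minimal surface in $M$ satisfies*

$$
|\partial\Sigma|^2\ge4\pi|\Sigma|+\kappa|\Sigma|^2 .
$$

**Corollary B.** *Let $\Sigma$ be a compact immersed surface in $M$, and let $f\ge0$ be smooth on $\Sigma$. Then*

$$
\Big(\int_\Sigma\big(|\nabla^\Sigma f|+f|H|\big)+\int_{\partial\Sigma}f\Big)^2\ \ge\ 4\pi\int_\Sigma f^2+\kappa\Big(\int_\Sigma f\Big)^2 .
$$

For $\kappa=0$ this is the Michael–Simon inequality [15] for surfaces, with the sharp constant in every codimension.

**Theorem C.** *Let $n\ge3$, and let $\omega_n$ be the volume of the unit $n$-ball. Every admissible $n$-varifold in $\mathbb R^N$ satisfies*

$$
L(V)\ \ge\ e^{-\frac{n-2}{2n}}\;n\,\omega_n^{1/n}\,A(V)^{\frac{n-1}n}.
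$$

Theorem C does not reach the conjectured constant $n\omega_n^{1/n}$. Its constant is, however, independent of $N$, whereas the constant in [4] tends to zero as $N\to\infty$.

### The method

Our proof resembles the comparison argument of Esteve and Palmer [9, Theorem 5.1], which goes back to Palmer [17]. One transplants the mean exit time function of a model disc to the surface, using the extrinsic distance $r$ from a pole. One then estimates its Laplacian by the ambient Hessian and applies the divergence theorem. For a minimal surface in a ball of radius $R$, this shows that $L/A$ is at least the corresponding ratio for the model disc of radius $R$. A second ingredient of [9] is the nonnegative remainder $|\nabla^\perp r|^2$ in the monotonicity formula [9, Proposition 4.5].

To obtain Theorem A we need the same comparison when $R$ is determined by the *area* of the surface. The surface need not lie in any ball of that radius, so we let the pole depend on the point. In $\mathbb R^N$, with $|\Sigma|=\pi$, we use a regularization of

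$$
\Psi(y)=\max_{|c-y|\le1}\Big\{|y-c|^2-1+\frac1\pi\int_\Sigma\log\Big(|y-z|^2+(1-|y-c|^2)(1-|z-c|^2)\Big)\,dz\Big\}.
$$

The first term is the radial comparison function with pole $c$. The integral is the logarithmic potential of the area measure after inversion in the unit sphere about $c$. Its Laplacian on a minimal surface is an integral of monotonicity remainders, so it is nonnegative.

The main point is that the gradient of this integral vanishes at $y$ whenever the maximizing pole is interior. Otherwise $\Psi(y)$ equals the logarithmic potential of $\Sigma$ itself, whose singularity supplies the required Laplacian. Both cases lead to $|\nabla\Psi|\le2$ and $\Delta_\Sigma\Psi\ge4$, and hence to $|\partial\Sigma|\ge2\pi$.

Logarithmic kernels were used for this problem in [6, 8, 20, 21]. For planar sets, the sharp gradient bound for the logarithmic potential is due to Ahlfors and Beurling [1]. Inverted charges are classical, and Brendle [3] used a related Green's function to estimate the area of free boundary minimal surfaces. The new step is the maximization over the pole, together with Lemma 3.

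## 2. Preliminaries

### The model

Put $k=\kappa/4$ and $\lambda(x)=1-k|x|^2$. We use the conformal model

$$
M=\{x\in\mathbb R^N:\lambda(x)>0\},\qquad g=\lambda^{-2}|dx|^2 .
$$

For $k=0$ this is $\mathbb R^N$. Let $\widetilde M\subset\mathbb R^{N+1}$ be the same model in one more dimension, so that $M=\widetilde M\cap\{x_{N+1}=0\}$. The extra dimension serves only to regularize kernels.

Let $G$ be the identity component of the isometry group of $M$. It acts properly on $M$ and transitively on unit tangent vectors. It also acts on $\widetilde M$ by isometries, which are Möbius transformations preserving $M$. For $a\in\mathbb R^N$, the flow of the Killing field

$$
X_a(x)=(1+k|x|^2)\,a-2k(a\cdot x)\,x
$$

lies in $G$. Note that $x\cdot X_a(x)=\lambda(x)\,a\cdot x$. The quantity

$$
\rho(y,z)=\frac{|y-z|^2}{\lambda(y)\lambda(z)}
$$

is a function of the distance in $\widetilde M$, so it is $G$-invariant.

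The symbols $D$, $|\cdot|$ and the dot product are Euclidean, while $\nabla$ and $|\cdot|_g$ refer to $g$. For a linear subspace $P\subset\mathbb R^N=T_yM$, let $\Delta_Pf(y)$ be the $g$-trace of $\nabla^2f(y)$ over $P$. Thus $\Delta_Pf=\operatorname{div}_P\nabla f$. Let $Q_P$ be the orthogonal projection of $\mathbb R^{N+1}$ onto $P^\perp$, and let $Q_P^0$ be the orthogonal projection onto $P^\perp\cap\mathbb R^N$. Then

$$
|Q_Pv|^2=|Q^0_Pv|^2+v_{N+1}^2 .
$$

Suppose that $\dim P=2$. The formula for the Hessian under a conformal change gives

$$
\Delta_Pf(y)=\lambda(y)^2\operatorname{tr}_PD^2f+4k\lambda(y)\;Q_Py\cdot Q_PDf. \tag{1}
$$

For $z\in\mathbb R^{N+1}\setminus\{y\}$, direct differentiation gives

$$
\operatorname{tr}_PD_y^2\log|y-z|^2=\frac{4|Q_P(y-z)|^2}{|y-z|^4}. \tag{2}
$$

The radial comparison function is $u=-k^{-1}\log\lambda$, with $u(y)=|y|^2$ when $k=0$. We have $Du=2y/\lambda$ and $D^2u=2I/\lambda+4k\,y\otimes y/\lambda^2$. Hence (1) gives

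$$
|\nabla u|_g=2|y|,\qquad \Delta_Pu=4+4k|Q_Py|^2\ge4 . \tag{3}
$$

### Two analytic lemmas

A *lower support* for a function $\Psi$ at $y$ is a smooth function $\psi$, defined near $y$, with $\psi\le\Psi$ and $\psi(y)=\Psi(y)$.

**Lemma 1.** *Let $\Psi:M\to\mathbb R$ be continuous, and let $w:M\to\mathbb R$ be continuous. Suppose that at each $y$ the function $\Psi$ has a lower support $\psi_y$ such that*

$$
|\nabla\psi_y(y)|_g\le\ell,\qquad \Delta_P\psi_y(y)\ge w(y)\quad\text{for all $n$-planes }P.
$$

*Suppose also that $\nabla^2\psi_y(y)$ is bounded below, locally uniformly in $y$. Then every admissible $n$-varifold satisfies*

$$
\int w\,d\|V\|\le\ell\,L(V).
$$

*Proof.* Let $f(t)$ be the restriction of $\Psi$ to a unit speed geodesic segment along which $\nabla^2\psi_y(y)\ge-Cg$. For $C'>C$, the function $f+C't^2/2$ minus an affine function has no interior local maximum. Indeed, its lower support would have a local maximum with positive second derivative. Hence $f+Ct^2/2$ is convex.

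It follows that the second difference quotients of $\Psi$ along geodesics are locally uniformly bounded below. It also follows that $f$ is locally Lipschitz. Where $f'$ exists, it equals the derivative of the lower support, so $|f'|\le\ell$. Thus $\Psi$ is $\ell$-Lipschitz.

Let $d\gamma$ be a right Haar measure on $G$. Let $\chi_j$ be smooth probability densities on $G$ whose supports shrink to the identity, and set

$$
\Psi_j(y)=\int_G\Psi(\gamma y)\,\chi_j(\gamma)\,d\gamma .
$$

Then $\Psi_j$ is $\ell$-Lipschitz. It is smooth, because $\Psi_j(\sigma0)=\int_G\Psi(\gamma0)\chi_j(\gamma\sigma^{-1})\,d\gamma$ is smooth in $\sigma\in G$.

Let $e_1,\dots,e_n$ be a $g$-orthonormal basis of $P\subset T_yM$. For each $\gamma$, the lower support at $\gamma y$ gives

$$
\liminf_{t\to0}\ t^{-2}\sum_i\Big[\Psi(\gamma\exp_y te_i)+\Psi(\gamma\exp_y(-te_i))-2\Psi(\gamma y)\Big]\ge w(\gamma y).
$$

The quotients are uniformly bounded below for $\gamma\in\operatorname{spt}\chi_j$. Fatou's lemma therefore gives

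$$
\Delta_P\Psi_j(y)\ge w_j(y):=\int_G w(\gamma y)\chi_j(\gamma)\,d\gamma .
$$

Use $\nabla\Psi_j$, cut off away from $\operatorname{spt}\|V\|$, in the definition of $L(V)$. This gives $\int w_j\,d\|V\|\le\ell L(V)$. Finally, $w_j\to w$ locally uniformly. ∎

**Lemma 2.** *For an admissible $n$-varifold and $\varepsilon>0$, define the continuous function*

$$
\theta_\varepsilon(y)=\frac{\lambda(y)^n}{\omega_n}\int\frac{\varepsilon^2}{(|y-z|^2+\varepsilon^2)^{(n+2)/2}}\,d\|V\|(z).
$$

*Then $\liminf_{\varepsilon\to0}\theta_\varepsilon(y)\ge1$ for $\|V\|$-almost every $y$.*

*Proof.* At almost every $y$, the $n$-dimensional density of $\|V\|$ exists and equals $\theta(y)\ge1$; see [19, Chapter 3]. At such a point, $m(r)=\|V\|(\{z:|z-y|<r\})$ satisfies $\lambda(y)^nm(r)/(\omega_nr^n)\to\theta(y)$ as $r\to0$. By Fubini's theorem,

$$
\theta_\varepsilon(y)=\int_0^\infty\frac{\lambda(y)^n\,m(\varepsilon s)}{\omega_n(\varepsilon s)^n}\cdot\frac{(n+2)s^{n+1}}{(1+s^2)^{(n+4)/2}}\,ds .
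$$

The second factor is the derivative of $(s^2/(1+s^2))^{(n+2)/2}$, so it has integral one. Apply Fatou's lemma. ∎

## 3. A comparison function with a moving pole

In Sections 3–5 all planes $P$ are two-dimensional.

Fix $T>0$ with $\lambda_T:=1-kT^2>0$. Let $B=\{x\in\mathbb R^N:|x|\le T\}$, which is a closed geodesic ball in $M$. Let $u_T$ be the value of $u$ on $\partial B$.

For $y\in\mathbb R^N$ and $z\in\mathbb R^{N+1}$ put

$$
E(y,z)=T^2-2y\cdot z+\frac{|y|^2|z|^2}{T^2},\qquad p(y,z)=\frac{2|z|^2}{T^2}\,y-2z .
$$

The derivative of $E$ with respect to $y$ in a direction $a\in\mathbb R^N$ is $a\cdot p$. If $|y|=T$, then $E(y,z)=|y-z|^2$.

Suppose that $z\notin\mathbb R^N$, and let $z^*=T^2z/|z|^2$. Then

$$
E=\frac{|z|^2}{T^2}|y-z^*|^2>0,\qquad p=\frac{2|z|^2}{T^2}(y-z^*).
$$

Hence (2) gives

$$
\operatorname{tr}_PD^2_y\log E=\frac{|Q_Pp|^2}{E^2}\ge0. \tag{4}
$$

Let $\mu$ be a probability measure with compact support in $\widetilde M\setminus M$. Define smooth functions on $M$ by

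$$
U_\mu(y)=T^2\int\log\rho(y,z)\,d\mu(z),\qquad h_\mu(y)=T^2\int\log\frac{E(y,z)}{\lambda_T\lambda(z)}\,d\mu(z),
$$

$$
F_\mu=u-u_T+h_\mu .
$$

Write $\gamma\mu$ for the push-forward of $\mu$ by $\gamma\in G$. Then

$$
F_\mu=U_\mu\ \text{ on }\partial B,\qquad U_{\gamma\mu}(\gamma y)=U_\mu(y). \tag{5}
$$

We also need the traces of the Hessian of $U_\mu$. We have $\log\rho(y,z)=\log|y-z|^2+ku(y)-\log\lambda(z)$. Applying (1)–(3) and completing the square gives

$$
\Delta_PU_\mu(y)=4T^2\Big(k+\int\frac{|Q_Pq(y,z)|^2}{|y-z|^4}\,d\mu(z)\Big), \tag{6}
$$

where

$$
q(y,z)=\lambda(y)(y-z)+k|y-z|^2\,y .
$$

Moving $y$ and $\mu$ together by an isometry amounts to moving the centre of $B$. The next lemma computes the effect of this motion on $F$.

**Lemma 3.** *Let $\gamma_t$ be the flow of $X_a$. For every $y\in M$,*

$$
\frac d{dt}\Big|_{t=0}F_{\gamma_t\mu}(\gamma_ty)=\frac{\lambda_T}{T^2}\Big((T^2-|y|^2)\,a+2(a\cdot y)\,y\Big)\cdot Dh_\mu(y). \tag{7}
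$$

*For every $y\in\partial B$,*

$$
y\cdot DU_\mu(y)+y\cdot Dh_\mu(y)=\frac{2T^2}{\lambda_T}. \tag{8}
$$

*Proof.* We have $X_a(y)\cdot Du(y)=2a\cdot y$ and $X_a(z)\cdot D\log\lambda(z)=-2k\,a\cdot z$. Since $\mu$ has mass one, the left side of (7) equals

$$
X_a(y)\cdot Dh_\mu(y)+T^2\int\frac{Z}{E}\,d\mu(z),
$$

where

$$
Z=X_a(z)\cdot D_zE+2k(a\cdot z)E+\frac{2a\cdot y}{T^2}E .
$$

Using $D_zE=2T^{-2}|y|^2z-2y$, we find

$$
X_a(z)\cdot D_zE+2k(a\cdot z)E=-2(1+k|z|^2)\,a\cdot y+2\Big(kT^2+\frac{|y|^2}{T^2}\Big)a\cdot z .
$$

Adding the last term of $Z$ gives

$$
Z=2\Big(kT^2+\frac{|y|^2}{T^2}\Big)a\cdot z-\frac{4(a\cdot y)(y\cdot z)}{T^2}+2\Big(\frac{|y|^2}{T^4}-k\Big)(a\cdot y)|z|^2 .
$$

This equals $b\cdot p(y,z)$, where

$$
b=-\Big(kT^2+\frac{|y|^2}{T^2}\Big)a+\frac{2(a\cdot y)}{T^2}\,y\in\mathbb R^N .
$$

The vector $b$ does not depend on $z$. The left side of (7) is therefore $(X_a(y)+b)\cdot Dh_\mu(y)$. Expanding $X_a(y)+b$ gives (7).

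Now let $|y|=T$. Then $E=|y-z|^2$ and $2y\cdot(y-z)+y\cdot p=2|y-z|^2$. Also $-y\cdot D\log\lambda(y)=2kT^2/\lambda_T$. So the left side of (8) is $T^2(2+2kT^2/\lambda_T)=2T^2/\lambda_T$. ∎

Define

$$
\Psi_\mu(y)=\max\{F_{\gamma\mu}(\gamma y):\ \gamma\in G,\ \gamma y\in B\}. \tag{9}
$$

The function $(\gamma,y)\mapsto F_{\gamma\mu}(\gamma y)$ is smooth on $G\times M$. Let $\tau_y\in G$ be the translation along the geodesic from $y$ to $0$; it depends continuously on $y$. The competitors in (9) are the maps $\sigma\tau_y$, where $\sigma$ ranges over the fixed compact set $\{\sigma\in G:\sigma0\in B\}$. So the maximum exists and $\Psi_\mu$ is continuous. Taking $\gamma y\in\partial B$ and using (5), we see that $\Psi_\mu\ge U_\mu$.

**Proposition 4.** *At every $y\in M$, the function $\Psi_\mu$ has a lower support $\psi_y$ with $|\nabla\psi_y(y)|_g\le2T$. The Hessians $\nabla^2\psi_y(y)$ are locally uniformly bounded. More precisely:*

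*(a) Suppose that $\Psi_\mu(y)>U_\mu(y)$. Let $\gamma$ be a maximizer in (9), and put $x=\gamma y$ and $P'=d\gamma_y(P)$. Then one can take $\psi_y=F_{\gamma\mu}\circ\gamma$, and for every plane $P$,*

$$
\Delta_P\psi_y(y)\ \ge\ 4+\lambda_T^2T^2\int\frac{|Q_{P'}p(x,z)|^2}{E(x,z)^2}\,d(\gamma\mu)(z)\ \ge\ 4. \tag{10}
$$

*(b) Suppose that $\Psi_\mu(y)=U_\mu(y)$. Then one can take $\psi_y=U_\mu$.*

*Proof.* (a) By (5), $|x|<T$. So $\gamma$ is a competitor in (9) at all points near $y$, and $F_{\gamma\mu}\circ\gamma$ is a lower support.

For every $a$, the map $\gamma_t\gamma$ is a competitor at $y$ when $|t|$ is small. Applying (7) to $x$ and $\gamma\mu$, we get

$$
\big((T^2-|x|^2)I+2x\otimes x\big)\,Dh_{\gamma\mu}(x)=0 .
$$

The matrix is positive definite, so $Dh_{\gamma\mu}(x)=0$. By (3), $|\nabla\psi_y(y)|_g=2|x|<2T$.

Since $Dh_{\gamma\mu}(x)=0$, formula (1) reduces to

$$
\Delta_{P'}h_{\gamma\mu}(x)=\lambda(x)^2\operatorname{tr}_{P'}D^2h_{\gamma\mu}(x).
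$$

Now (10) follows from (3), (4) and $\lambda(x)\ge\lambda_T$.

(b) The function $U_\mu$ is a lower support because $\Psi_\mu\ge U_\mu$ everywhere. Let $v\in T_yM$ be a $g$-unit vector. Choose $\gamma\in G$ such that $x=\gamma y\in\partial B$ and $d\gamma_y(v)=\lambda_Tx/T$, the outward unit normal. By (5), this $\gamma$ is a maximizer in (9).

Take $a=-x$. Then $x\cdot X_a(x)<0$, so $\gamma_t\gamma$ is a competitor for small $t\ge0$. The derivative in (7), at $x$ and $\gamma\mu$, is therefore nonpositive. It equals $-2\lambda_T\,x\cdot Dh_{\gamma\mu}(x)$, so $x\cdot Dh_{\gamma\mu}(x)\ge0$. By (5) and (8),

$$
dU_\mu(v)=\frac{\lambda_T}{T}\,x\cdot DU_{\gamma\mu}(x)\le2T .
$$

Since $v$ was arbitrary, $|\nabla U_\mu(y)|_g\le2T$.

Finally, when $y$ ranges over a compact set, all competitors $\gamma$ lie in a compact subset of $G$. This gives the bound on the Hessians. ∎

## 4. Proof of the inequalities

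### The inequality in Theorem A

Write $A=A(V)$ and $L=L(V)$. Choose $T$ by

$$
T^{-2}=k+\frac\pi A . \tag{11}
$$

Then $kT^2<1$. A totally geodesic disc through the centre of $B$ has area $\pi T^2/\lambda_T=A$.

For small $\varepsilon\ge0$, let $\mu_\varepsilon$ be the push-forward of $\|V\|/A$ under $z\mapsto(z,\varepsilon)$. For small $\varepsilon>0$ this is a probability measure with compact support in $\widetilde M\setminus M$.

On the support of $\mu_\varepsilon$, the last coordinate of $q(y,\cdot)$ is $-\lambda(y)\varepsilon$. So (6) becomes

$$
\Delta_PU_{\mu_\varepsilon}(y)=4T^2\Big(k+\frac\pi A\theta_\varepsilon(y)\Big)+4T^2\int\frac{|Q^0_Pq(y,z)|^2}{|y-z|^4}\,d\mu_\varepsilon(z), \tag{12}
$$

with $\theta_\varepsilon$ as in Lemma 2. Put

$$
w_\varepsilon=4\min\Big\{1,\ T^2\Big(k+\frac\pi A\theta_\varepsilon\Big)\Big\}.
$$

By (10) and (12), the lower supports of $\Psi_{\mu_\varepsilon}$ satisfy $\Delta_P\psi_y(y)\ge w_\varepsilon(y)$ in both cases of Proposition 4. Lemma 1 gives

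$$
\int w_\varepsilon\,d\|V\|\le2TL .
$$

We have $0\le w_\varepsilon\le4$. By Lemma 2 and (11), $w_\varepsilon\to4$ almost everywhere with respect to $\|V\|$. Hence $4A\le2TL$, that is,

$$
L^2\ge\frac{4A^2}{T^2}=4\pi A+\kappa A^2 .\qquad∎
$$

### Proof of Corollary B

For almost every $t>0$, the set $\Sigma_t=\{f\ge t\}$ is empty or a compact surface with piecewise smooth boundary. Let $a(t)$ be its area. Apply in turn the coarea formula, the inequality just proved, and Minkowski's inequality:

$$
\begin{aligned}
\int_\Sigma\big(|\nabla^\Sigma f|+f|H|\big)+\int_{\partial\Sigma}f
&=\int_0^\infty\Big(|\partial\Sigma_t|+\int_{\Sigma_t}|H|\Big)dt\\
&\ge\int_0^\infty\sqrt{4\pi a+\kappa a^2}\,dt\\
&\ge\Big[4\pi\Big(\int_0^\infty\!\sqrt a\,dt\Big)^2+\kappa\Big(\int_0^\infty\! a\,dt\Big)^2\Big]^{1/2}.
\end{aligned}
$$

We have $\int_0^\infty a\,dt=\int_\Sigma f$. Since $a$ is nonincreasing,

$$
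\Big(\int_0^\infty\sqrt a\,dt\Big)^2\ge\int_0^\infty2t\,a(t)\,dt=\int_\Sigma f^2 .\qquad∎
$$

## 5. The equality case of Theorem A

A totally geodesic round disc of multiplicity one gives equality. Conversely, suppose that $V$ gives equality, so that $4A=2TL$.

**Step 1. The support of $\|V\|$ lies in an affine $2$-plane or a round $2$-sphere of $\mathbb R^N$.**

Suppose not. Elements of $G$ are Möbius transformations, so no measure $\gamma\mu_0$ is supported in such a plane or sphere either.

For $\xi\in\mathbb R^N$, consider the set

$$
\{v\in\mathbb R^N:\ Q^0_P(v-|v|^2\xi)=0\}. \tag{13}
$$

If $\zeta:=Q^0_P\xi$ vanishes, this set is $P$. Otherwise it consists of the points $v'+t\zeta$ with $v'\in P$ and $t=|v'|^2+t^2|\zeta|^2$, and these form a round $2$-sphere.

Now consider

$$
J_1=\int|Q^0_Pp(x,z)|^2\,d(\gamma\mu_\varepsilon)(z),\qquad J_2=\int|Q^0_Pq(y,z)|^2\,d\mu_\varepsilon(z).
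$$

Both are continuous in all their parameters, up to and including $\varepsilon=0$. The zero set in $\mathbb R^N$ of the first integrand has the form (13), with $v=z$ and $\xi=x/T^2$. So does that of the second, with $v=z-y$ and $\xi=ky/\lambda(y)$. Hence $J_1$ and $J_2$ are positive at $\varepsilon=0$.

Let $K\subset M$ be a compact neighbourhood of $\operatorname{spt}\|V\|$. The parameters $(y,\gamma,P)$ with $y\in K$ and $x=\gamma y\in B$ form a compact set. On this set $J_1$ and $J_2$ have a positive lower bound, uniformly for small $\varepsilon$. The denominators $E^2$ in (10) and $|y-z|^4$ in (12) are uniformly bounded above.

So there is $\eta>0$, independent of small $\varepsilon>0$, such that the lower supports of $\Psi_{\mu_\varepsilon}$ satisfy

$$
\Delta_P\psi_y(y)\ge w_\varepsilon(y)+\eta\qquad\text{for all }y\in K\text{ and all }P.
$$

Let $\chi:M\to[0,1]$ be continuous, supported in $K$, and equal to one on $\operatorname{spt}\|V\|$. Apply Lemma 1 with $w=w_\varepsilon+\eta\chi$ and let $\varepsilon\to0$. This gives $(4+\eta)A\le2TL$, a contradiction.

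**Step 2. The varifold is a totally geodesic disc.**

Let $S$ be the intersection of $M$ with the plane or sphere from Step 1. It is a complete, simply connected, totally umbilic surface: a totally geodesic plane, a sphere, a horosphere or an equidistant surface. Its mean curvature vector has constant length $|H|_g=2\beta$, and its Gauss curvature is $K_S=\beta^2-\kappa$.

Extend $\theta$ by zero to $S$. Then $\|V\|=\theta\,\mathcal H^2|_S$, and the tangent planes of $V$ agree almost everywhere with those of $S$.

Let $X$ be a compactly supported $C^1$ tangent field on $S$ with $|X|_g\le1$, and let $s_1^2+s_2^2=1$. Consider the field $s_1X-s_2H/|H|_g$, omitting the second term if $\beta=0$. Extend it off $S$ by parallel transport along short normal geodesics, and cut it off away from $\operatorname{spt}\|V\|$. The resulting field has norm at most one, so

$$
L\ge s_1\int_S\theta\operatorname{div}_SX+2s_2\beta A .
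$$

Thus $\theta\in BV(S)$. Optimizing over $X$, $s_1$ and $s_2$ gives

$$
L^2\ge \operatorname{TV}(\theta)^2+4\beta^2A^2, \tag{14}
$$

where $\operatorname{TV}(\theta)$ is the total variation of $\theta$ on $S$.

We use the classical isoperimetric inequality on $S$ (see [14, 16]). A set of finite perimeter and area $a$ has perimeter at least $\sqrt{4\pi a-K_Sa^2}$. When $K_S\le0$ and $a>0$, equality holds only for geodesic discs, up to null sets.

For $t>0$, let $a(t)$ be the area of $\{\theta>t\}$. Then $\int_0^\infty a\,dt=A$. Also $a(t)\le A$, because $\theta\ge1$ wherever $\theta>0$. The coarea formula for $BV$ functions [10] gives

$$
\operatorname{TV}(\theta)\ \ge\ \int_{\{a>0\}}a(t)\sqrt{\frac{4\pi}{a(t)}-K_S}\;dt\ \ge\ A\sqrt{\Big(\frac{4\pi}A-K_S\Big)_+}. \tag{15}
$$

Combining (14) and (15), we obtain

$$
L^2\ge4\pi A+\kappa A^2+3\beta^2A^2 .
$$

Hence $\beta=0$, so $S$ is totally geodesic, and both inequalities in (15) are equalities. For almost every $t\in(0,1)$, the set $\{\theta>t\}=\{\theta\ge1\}$ is therefore a geodesic disc of area $A$. Since $\int_S\theta=A$, we have $\theta=1$ almost everywhere on this disc. This completes the proof of Theorem A. ∎

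## 6. Proof of Theorem C

Now $k=0$ and $P$ denotes an $n$-plane. Put $\alpha=(n-2)/2$. By scaling we may assume that $A=A(V)=\omega_ne^{-\alpha}$. The claim is then $L(V)\ge nA$.

Take $T=1$, and replace the potentials of Section 3 by

$$
U_\mu(y)=-\frac1\alpha\log\int|y-z|^{-2\alpha}\,d\mu(z),\qquad h_\mu(y)=-\frac1\alpha\log\int E(y,z)^{-\alpha}\,d\mu(z).
$$

Set $F_\mu(y)=|y|^2-1+h_\mu(y)$, and define $\Psi_\mu$ by (9). Property (5) still holds.

Lemma 3 also still holds. Indeed, the first derivatives of $h_\mu$, in $y$ or under a translation of $\mu$, are averages of the corresponding derivatives of $\log E$. The average is taken with respect to the probability measure proportional to $E(y,\cdot)^{-\alpha}\mu$. When $|y|=1$, the same measure represents $DU_\mu$ as an average of $D_y\log|y-z|^2$. The proof of Lemma 3 only averages identities that hold for each $z$, so it applies unchanged.

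The proof of Proposition 4 therefore gives lower supports with gradient at most $2$ and locally uniformly bounded Hessians, in the same two cases (a) and (b). It remains to estimate their traces. We use

$$
\operatorname{tr}_PD_y^2|y-z|^{2-n}=-n(n-2)\frac{|Q_P(y-z)|^2}{|y-z|^{n+2}},\qquad \Delta_P(-\log W)\ge-\frac{\Delta_PW}{W}, \tag{16}
$$

where the second formula holds for any smooth $W>0$. Let $\mu=\mu_\varepsilon$ be as in Section 4.

In case (a), $E(\cdot,z)^{-\alpha}$ is a positive multiple of $|\cdot-z^*|^{2-n}$. By (16), the Hessian of $h_{\gamma\mu}$ has nonnegative trace over every $n$-plane. Hence $\Delta_P\psi_y(y)\ge2n$.

In case (b), use a competitor $\gamma$ with $\gamma y=0$. Since $E(0,z)=1$, we get

$$
U_\mu(y)=\Psi_\mu(y)\ge F_{\gamma\mu}(0)=-1 .
$$

So $W(y):=\int|y-z|^{2-n}\,d\mu(z)\le e^\alpha$. On the support of $\mu$ we have $|Q_P(y-z)|\ge\varepsilon$. Thus (16) gives

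$$
\Delta_PU_\mu(y)\ \ge\ \frac{n(n-2)}{\alpha\,W(y)}\cdot\frac{\omega_n}{A}\,\theta_\varepsilon(y)\ \ge\ 2n\,\theta_\varepsilon(y).
$$

Lemma 1 now yields

$$
2n\int\min\{1,\theta_\varepsilon\}\,d\|V\|\le2L(V).
$$

Letting $\varepsilon\to0$ and using Lemma 2, we obtain $L(V)\ge nA$. ∎

## References

1. L. Ahlfors and A. Beurling, *Conformal invariants and function-theoretic null-sets*, Acta Math. 83 (1950).
2. F. Almgren, *Optimal isoperimetric inequalities*, Indiana Univ. Math. J. 35 (1986).
3. S. Brendle, *A sharp bound for the area of minimal surfaces in the unit ball*, Geom. Funct. Anal. 22 (2012).
4. S. Brendle, *The isoperimetric inequality for a minimal submanifold in Euclidean space*, J. Amer. Math. Soc. 34 (2021).
5. T. Carleman, *Zur Theorie der Minimalflächen*, Math. Z. 9 (1921).
6. J. Choe, *The isoperimetric inequality for a minimal surface with radially connected boundary*, Ann. Scuola Norm. Sup. Pisa 17 (1990).
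7. J. Choe, *Isoperimetric inequalities of minimal submanifolds*, in Global Theory of Minimal Surfaces, Clay Math. Proc. 2 (2005).
8. J. Choe and R. Gulliver, *The sharp isoperimetric inequality for minimal surfaces with radially connected boundary in hyperbolic space*, Invent. Math. 109 (1992).
9. A. Esteve and V. Palmer, *Mean curvature and compactification of surfaces in a negatively curved Cartan–Hadamard manifold*, arXiv preprint, June 2012.
10. W. Fleming and R. Rishel, *An integral formula for total gradient variation*, Arch. Math. 11 (1960).
11. M. Gaudet, *Alexandrov's theorem for integral varifolds and applications to geometric inequalities*, arXiv:2609.20628.
12. B.-X. Han and Z.-F. Xu, *Optimal transport and the ABP method in higher codimension*, arXiv:2608.27248.
13. P. Li, R. Schoen and S.-T. Yau, *On the isoperimetric inequality for minimal surfaces*, Ann. Scuola Norm. Sup. Pisa 11 (1984).
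14. Yu. Burago and V. Zalgaller, *Geometric Inequalities*, Springer, 1988.
15. J. Michael and L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).
16. R. Osserman, *The isoperimetric inequality*, Bull. Amer. Math. Soc. 84 (1978).
17. V. Palmer, *Isoperimetric inequalities for extrinsic balls in minimal submanifolds and their applications*, J. London Math. Soc. 60 (1999).
18. M. Santilli, *The optimal isoperimetric inequality for varifolds*, arXiv:2609.24716.
19. L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.
20. A. Stone, *On the isoperimetric inequality on a minimal surface*, Calc. Var. Partial Differential Equations 17 (2003).
21. P. Topping, *Relating diameter and mean curvature for submanifolds of Euclidean space*, Comment. Math. Helv. 83 (2008).
22. R. Tsiamis, *The sharp isoperimetric inequality for varifolds in codimension two*, arXiv:2609.22447.
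23. B. White, *Lectures on minimal surface theory*, arXiv:1308.3325.
24. Z.-F. Xu and Z.-N. Zhu, *Sharp Sobolev inequalities on minimal immersions via optimal transport*, arXiv:2610.13052.
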